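\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}
\newtheorem{nasi}[thm]{}

\begin{document}

\title[BERTINI THEOREM FOR ORDINARITY]
{A Bertini theorem for ordinary varieties in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in odd characteristic, a general hypersurface section of large
degree of an ordinary smooth projective variety is ordinary in the sense of
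Bloch and Kato. More precisely, we determine which smooth projective varieties
contain ordinary complete intersections of a given dimension and large degrees.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Ordinarity is the basic genericity condition on the cohomology of a variety in
characteristic $p>0$. A smooth projective variety $X$ is {\em ordinary} if
$$H^i(X,B^j_X)=0$$
for all $i$ and $j$, where $B^j_X=d\Omega^{j-1}_X$ is the sheaf of locally exact
$j$-forms (cf. \cite[Section~7]{BK}, \cite{IR}). The case $j=1$ says that the
Hasse--Witt matrices of $X$ are invertible. When the crystalline cohomology has
no torsion, the full condition says that the Newton polygons are equal to the
Hodge polygons.

Illusie proved that a general complete intersection in a projective space is
ordinary \cite{Illusie}. He degenerates hypersurfaces to reducible ones, and the
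induction starts because linear subspaces are ordinary. An arbitrary variety has
no evident ordinary divisor from which to start. This leads to the following
question. Is a general hypersurface section of large degree of an ordinary
variety again ordinary? We show that it is, in every dimension, if $p$ is odd.

\begin{thm}[Bertini theorem for ordinarity]\label{0main}
Let $X$ be an ordinary smooth projective variety over an algebraically closed
field of characteristic $p\geq 3$. Let $A$ be an ample Cartier divisor. Then a
general member of $|mA|$ is ordinary for every $m\gg 0$.
\end{thm}

This is a special case of a criterion which also applies to varieties that are
not ordinary.

\begin{thm}[Ordinarity of complete intersections]\label{0ci}
Let $X$ be a smooth projective variety over an algebraically closed field of
characteristic $p\geq 3$. Let $A$ be an ample Cartier divisor. Write
$\dim X=d+c$ with $d\geq 0$ and $c\geq 1$. Then there is an integer $m_0$ such
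that the following are equivalent for all $m_1,\dots,m_c\geq m_0$.
\begin{enumerate}
\item $H^i(X,B^j_X)=0$ whenever $i+j\leq d$.
\item The intersection of general members of $|m_1A|,\dots,|m_cA|$ is ordinary.
\item For every closed point $y\in X$, the intersection of general members of
$|m_1A|,\dots,|m_cA|$ passing through $y$ is ordinary.
\end{enumerate}
\end{thm}

We also degenerate to a reducible divisor $D_1+\dots+D_r$, but we allow its
components to be non-ordinary. A first order smoothing defines a pairing between
the cohomology groups of the sheaves $B^j_{D_a}$, and the smoothing is ordinary
if this pairing is perfect. If the pairing is degenerate for a large $r$, then we
obtain cohomology classes which depend rationally on the divisors $D_a$ and
satisfy a bilinear identity. We show that these classes must have poles whose
leading coefficients are forms of top degree on two subvarieties of complementary
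dimensions. Evaluating the forms at an intersection point contradicts the
identity.

\begin{nasi}[Overview of contents]
Section~1 collects the properties of the sheaves $B^j$. Section~2 contains a
Lefschetz theorem which allows isolated singularities. In Section~3, we construct
the pairing. In Section~4, we set up the induction and compute the cohomology of
the universal hypersurface section in low degrees. This is used in Section~5 to
produce the poles. Theorem~\ref{0main} and Theorem~\ref{0ci} are proved in
Section~6. Section~7 gives examples.
\end{nasi}

\begin{nasi}[Overview of related literature]
We recall the closest results and the origins of our methods.

(Generic ordinarity)
For hypersurfaces in a projective space, the generic invertibility of the
Hasse--Witt matrix goes back to \cite{Koblitz} and \cite{Miller}. Another proof
is given in \cite{AS}, and \cite{HLYY} extends it to hypersurfaces in toric
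varieties. These results concern only $j=1$. \cite{Illusie} treats all $j$ for
complete intersections in a projective space. We know of no published result of
this kind for an arbitrary ordinary variety.

(Methods)
The use of reducible degenerations comes from \cite{Illusie}, and we rely on the
logarithmic Cartier isomorphism of \cite{Kato}. The relation between the variation
of the Hasse--Witt matrix and the Kodaira--Spencer map is classical
(cf. \cite{Katz}). Theorem~\ref{nori} is an analogue of Nori's connectivity
theorem \cite{Nori}, and we follow his idea of projecting the universal family to
the ambient variety. The proof of Proposition~\ref{bounded} is the usual argument
that finite determinacy holds in general (cf. \cite{Tougeron}). Step~2 of
Theorem~\ref{hypersurface} is an elementary form of a principle of stability
theory: an indiscernible sequence is independent over a suitable base.
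\end{nasi}

\section{Notations}

The base field $k$ is algebraically closed of characteristic $p>0$. From Section~4
on, $p$ is odd. A scheme over an extension field is called ordinary if it is
smooth, projective and geometrically ordinary. The empty scheme is ordinary.

Let $Z$ be the zero scheme of sections $s_1,\dots,s_c$ of invertible sheaves on a
smooth variety. We write $\Sing Z$ for the subscheme of $Z$ defined by the
$c\times c$ minors of $(ds_1,\dots,ds_c)$, and we set
$Z^\circ:=Z\setminus\Sing Z$. When we call such a $Z$ smooth or ordinary, we
include the condition $Z=Z^\circ$. In a family, we use relative differentials.
For a divisor $E=\sum E_a$, its {\em strata} are the schemes
$E_J:=\bigcap_{a\in J}E_a$ with $J\neq\emptyset$.

Let $X$ be smooth over a base scheme, let $E$ be a relative simple normal crossing
divisor and let $0\leq E'\leq E$. Consider the relative de Rham complex
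$\Omega^\bullet=\Omega^\bullet_X(\log E)(-E')$. Let $\Omega^j_{\rm cl}$ and
$B^j=B^j_X(\log E)(-E')$ be its cycles and boundaries. Let $\Omega'^j$ be the
base change of $\Omega^j$ to the Frobenius twist $X'$, whose underlying space we
identify with that of $X$. The Cartier operator $C$ gives exact sequences
\begin{equation}\label{cartier}
0\to\Omega^j_{\rm cl}\to\Omega^j\to B^{j+1}\to 0,\qquad
0\to B^j\to\Omega^j_{\rm cl}\overset{C}\to\Omega'^j\to 0.
\end{equation}
Hence $B^j$ is a coherent sheaf on $X'$ which is flat over the base and commutes
with base change. In particular, ordinarity is an open condition. We abbreviate
$$\Omega^j_{X,E}:=\Omega^j_X(\log E)(-E),\qquad B^j_{X,E}:=B^j_X(\log E)(-E).$$

An exact sequence of such complexes which respects the Cartier isomorphisms
induces exact sequences of the sheaves $B^j$. Thus, if $E+G$ is simple normal
crossing, then restriction gives a resolution
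\begin{equation}\label{restriction}
0\to B^j_{X,E+G}\to B^j_{X,G}\to\bigoplus_{|J|=1}B^j_{E_J,G}
\to\bigoplus_{|J|=2}B^j_{E_J,G}\to\cdots.
\end{equation}
If $E$ is smooth, then the residue gives an exact sequence
\begin{equation}\label{residue}
0\to B^j_X(\log G)\to B^j_X(\log(E+G))\to B^{j-1}_E(\log G)\to 0.
\end{equation}
There are the same sequences with poles along some components of $G$ and zeros
along the others. Consequently, {\em adding poles or zeros along a divisor whose
strata are ordinary does not change the cohomology of $B^j$.}

If $X$ is smooth and projective of dimension $d$ over $k$, then $\chi(B^j_X)=0$ by
(\ref{cartier}). Moreover, $(d\mu,\gamma)\mapsto C(\mu\wedge\gamma)$ defines a
perfect pairing
\begin{equation}\label{duality}
B^j_X(\log E)\times B^{d+1-j}_{X,E}\to\omega_{X'}.
\end{equation}

We say that a smooth projective variety $X$ {\em satisfies $(O_e)$} if
$H^i(X,B^j_X)=0$ whenever $i+j\leq e$.

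\section{Lefschetz theorem for singular complete intersections}

In this section, we compare the cohomology of $B^j$ on a variety and on the smooth
locus of a complete intersection. We begin with a formal way to pass from
$\Omega^a$ to $B^j$. It will be applied to mapping fibers of pull-back maps.

\begin{prop}\label{devissage}
Let $M(\Omega^a)$, $M(\Omega^a_{\rm cl})$, $M(B^a)$ and $M(\Omega'^a)$ be
complexes which vanish for $a\gg0$ and form distinguished triangles as in
{\rm (\ref{cartier})}. Assume that $H^iM(\Omega^a)=H^iM(\Omega'^a)=0$ whenever
$a\geq1$ and $i+a<d$. Let $j\geq1$. Then $H^iM(B^j)=0$ for $i+j<d$, and the kernel
of $H^{d-j}M(B^j)\to H^{d-j}M(\Omega^j)$ embeds into $H^{d-j-1}M(B^{j+1})$.
\end{prop}

\begin{proof}
We use descending induction on $j$. By the first triangle,
$H^iM(\Omega^j_{\rm cl})=0$ for $i<d-j$, and the kernel of
$H^{d-j}M(\Omega^j_{\rm cl})\to H^{d-j}M(\Omega^j)$ is $H^{d-j-1}M(B^{j+1})$. By
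the second one, $H^iM(B^j)\to H^iM(\Omega^j_{\rm cl})$ is injective for
$i\leq d-j$.
\end{proof}

\begin{prop}[Lefschetz theorem]\label{lefschetz}
Let $X$ be a smooth projective variety, let $A$ be an ample Cartier divisor and
let $\ell\geq0$. Then there is an integer $m_0$ with the following property. Let
$Z$ be a complete intersection of dimension $d\geq1$ of members of
$|m_1A|,\dots,|m_cA|$, where all $m_a\geq m_0$. Assume that $\Sing Z$ is finite of
length at most $\ell$. Then
$$H^i(X,B^j_X)\to H^i(Z^\circ,B^j_{Z^\circ})$$
is bijective for $i+j<d$ and injective for $i+j=d$.
\end{prop}

\begin{proof}
By Proposition~\ref{devissage}, applied with $d+1$ in place of $d$, it is enough
to prove the same assertion for $\Omega^a$ with $1\leq a\leq d$.

Choose $m_0$ as follows. For $m\geq m_0$, every $\Omega^b_X(-mA)$ has cohomology
only in the top degree, and the sections of $\omega_X(mA)$ surject onto every
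subscheme of length at most $\ell$. By the Koszul complex, for $i<d$ we have
$$H^i(Z,\Omega^b_X(-mA)|_Z)=0,\qquad
H^i(X,\Omega^b_X)\simeq H^i(Z,\Omega^b_X|_Z).$$
Let $\mathcal N$ be the normal bundle of $Z$. Consider the complex $\mathcal E$
with
$$\mathcal E^{-u}=\Omega^{a-u}_X|_Z\otimes({\rm Sym}^u\mathcal N)^\vee
\qquad(0\leq u\leq a),$$
which resolves $\Omega^a_{Z^\circ}$ on $Z^\circ$. We obtain
$H^i(X,\Omega^a_X)\simeq H^i(Z,\mathcal E)$ for $i<d-a$, and an exact sequence
$$0\to H^{d-a}(X,\Omega^a_X)\to H^{d-a}(Z,\mathcal E)\to H^d(Z,\mathcal E^{-a}).$$

Set $\Sigma:=\Sing Z$. Since $Z$ is Cohen--Macaulay, $H^i_\Sigma(\mathcal E)=0$
for $i<d-a$. So it remains to see that
$H^{d-a}_\Sigma(\mathcal E)\to H^d(Z,\mathcal E^{-a})$ is injective. By local
duality and Serre duality, the dual map is
$$H^0(Z,{\rm Sym}^a\mathcal N\otimes\omega_Z)\to
H^0(Z,{\rm Sym}^a\mathcal Q\otimes\omega_Z),$$
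where $\mathcal Q$ is the cokernel of $T_X|_Z\to\mathcal N$. Here
${\rm Sym}^a\mathcal Q$ is an $\OO_\Sigma$-module, and
${\rm Sym}^a\mathcal N\otimes\omega_Z$ is a direct sum of sheaves
$\omega_X(mA)|_Z$ with $m\geq m_0$. Hence this map is surjective.
\end{proof}

For a smooth projective scheme $Z$ of dimension $d$, we set
$$K^j(Z):=H^{d-j}(Z,B^j_Z).$$
Combining the Lefschetz theorem with (\ref{duality}) and $\chi(B^j)=0$, we get the
following.

\begin{cor}\label{middle}
In Proposition~\ref{lefschetz}, assume that $X$ satisfies $(O_d)$ and that $Z$ is
smooth. Then $\dim K^j(Z)=\dim K^{d+1-j}(Z)$ for $1\leq j\leq d$, and $Z$ is
ordinary if and only if all these spaces vanish.
\end{cor}

The hypothesis on $\Sing Z$ fails only in large codimension.

\begin{prop}\label{bounded}
Let $Y$ be a smooth projective variety of dimension $n$ and let $A$ be an ample
Cartier divisor. Then there is an integer $\ell$ with the following property. For
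$m\gg0$ and $1\leq c\leq n$, outside a closed subset of $|mA|^c$ of codimension
greater than $n+2$, the scheme $\Sing Z$ is finite of length at most $\ell$.
\end{prop}

\begin{proof}
For a $c$-tuple in $R=k[[x_1,\dots,x_n]]$, let $\mathfrak a$ be the ideal generated
by the tuple and the maximal minors of its Jacobian matrix. The condition
$\dim_kR/(\mathfrak a+\m^u)\geq u$ defines a closed subset $\Gamma_u$ of the space
of $u$-jets. Outside $\Gamma_u$ we have $\dim_kR/\mathfrak a<u$ by Nakayama's
lemma. In particular, $\Gamma_{u+1}$ lies over $\Gamma_u$.

If the codimensions of the $\Gamma_u$ were bounded, then their components of
least codimension would stabilize. Some jet would then have all its extensions in
every $\Gamma_u$. This is impossible, since a general polynomial extension of high
degree is smooth away from the origin by Bertini's theorem.

Choose $u$ such that $\Gamma_u$ has codimension greater than $2n+2$. For $m\gg0$,
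the system $|mA|$ separates $u$-jets at any $n+3$ points. Then the tuples with a
jet in $\Gamma_u$ at some point have codimension greater than $n+2$. The same is
true for the tuples with $n+3$ singular points, because a singularity at a given
point imposes $n+1$ conditions. We can take $\ell=(n+2)u$.
\end{proof}

\section{Smoothing of reducible divisors}

In this section, we study the pencil spanned by a reducible divisor and a general
divisor. Let us first define the pairing which controls it.

\begin{dfn}\label{pairing}
Let $Y$ be a smooth projective variety of dimension $n\geq2$. Let
$D=\sum_{a=1}^rD_a$ be a simple normal crossing divisor such that $D_J$ is ordinary
for $|J|\geq2$. Let $j,j'\geq1$ with $j+j'=n$. By (\ref{restriction}), we have
connecting maps
$$\partial:K^j(D_a)\simeq H^{j'-1}(D_a,B^j_{D_a,D-D_a})\to H^{j'}(Y,B^j_{Y,D}).$$
The wedge product sends $\Omega^j_{Y,D}\otimes\Omega^{j'}_{Y,D}$ to
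$\omega_Y(-D)$. For $\phi\in H^0(Y,\OO_Y(D))$, $\alpha\in\bigoplus K^j(D_a)$ and
$\xi\in\bigoplus K^{j'}(D_a)$, we set
$$\langle\alpha,\xi\rangle_\phi:=\Tr(\phi\,\partial\alpha\wedge\partial\xi),$$
where $\Tr:H^n(Y,\omega_Y)\to k$ is the trace.
\end{dfn}

Exchanging $j$ and $j'$ transposes the pairing up to sign, and the pairing is
symmetric if $j=j'$. If $\phi$ has no pole along $D_a$, then the pairing is the
one attached to $D-D_a$. Indeed, $\partial K^j(D_a)$ maps to zero in
$H^{j'}(Y,B^j_{Y,D-D_a})$, and similarly for $j'$.

\begin{prop}\label{smoothing}
Let $Y$ be a projective scheme. Let $D=\sum D_a$ and $G$ be the divisors of two
sections $s$ and $g$ of an invertible sheaf. Assume that, near $D$, the scheme $Y$
is smooth of dimension $n\geq2$ and $D+G$ is simple normal crossing. Assume that
the strata of $D+G$ of codimension at least two are ordinary. Let $D_\epsilon$ be
the generic member of the pencil $s=\epsilon g$.
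\begin{enumerate}
\item If every $D_a$ is ordinary, then $D_\epsilon$ is ordinary.
\item If $Y$ is a smooth variety and $\langle\ ,\ \rangle_{g/s}$ has no left kernel
in $\bigoplus K^j(D_a)$, then $K^j(D_\epsilon)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $E:=D+G$, $\phi:=g/s$ and $\vartheta:=d\log\phi$. Let $\mathcal D$ be the family
$s=\epsilon g$ over $k[\epsilon]_{(\epsilon)}$.

\setcounter{step}{0}
\begin{step}
We construct flat sheaves $\mathcal B^j$ on this family and prove (1).

In suitable local coordinates, $\mathcal D$ is given by $t_1\cdots t_u=\epsilon$
or by $t_1\cdots t_u=\epsilon w$. With its toric log structure, it is log smooth
over the base. It is of Cartier type because the special fiber is reduced. Its
relative log de Rham complex is the restriction to $\mathcal D$ of
$\Omega^\bullet_Y(\log E)/\vartheta\wedge\Omega^{\bullet-1}_Y(\log E)$. By
\cite[Theorem~4.12]{Kato}, the sequences (\ref{cartier}) are exact for a log smooth
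morphism of Cartier type. Hence the boundaries $\mathcal B^j$ of this complex are
flat and commute with base change.

The generic fiber $D_\epsilon$ is smooth, and the strata of its boundary are the
$D_J\cap G$. So the generic fiber of $\mathcal B^j$ has the same cohomology as
$B^j_{D_\epsilon}$.

On $D_a$, the map $\mu\mapsto\Res_{D_a}(\vartheta\wedge\mu)$ identifies the above
complex with $\Omega^\bullet_{D_a}(\log(E-D_a))$. Hence the special fiber
$\mathcal B^j_0$ has a filtration with graded pieces
$$B^j_{D_a}(\log(E-D_a))(-D_1-\dots-D_{a-1}).$$
It follows that $\bigoplus_aB^j_{D_a,D-D_a}\to\mathcal B^j_0$ induces isomorphisms
$$\bigoplus_aH^i(D_a,B^j_{D_a})\simeq H^i(\mathcal B^j_0).$$
Now (1) follows by semicontinuity.
\end{step}

\begin{step}
We prove (2).

Set $i:=n-1-j$. Pull-back of forms maps the first of the exact sequences
$$0\to B^j_{Y,D}\to B^j_Y\to B^j_Y/B^j_{Y,D}\to0,$$
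$$0\to\mathcal B^j_0\overset{\epsilon}\to\mathcal B^j/\epsilon^2
\to\mathcal B^j_0\to0$$
to the second. Since $\epsilon\phi=1$ on $\mathcal D$, the map on the left terms
is $\gamma\mapsto\phi\gamma$. Let $\delta$ be the connecting map of the second
sequence. For $\alpha\in\bigoplus K^j(D_a)=H^i(\mathcal B^j_0)$, we get
$\delta\alpha=\phi\,\partial\alpha$. The map
$$B^j_{Y,D}\to B^{j+1}_Y(\log D),\qquad
\gamma\mapsto d(\phi\gamma)=\vartheta\wedge\phi\gamma$$
sends $\partial\alpha$ to a class $\lambda$, and the restriction of $\delta\alpha$
to $D_a$ is $\Res_{D_a}\lambda$. Here we use that the poles along $G$ do not change
the cohomology on $D_a$.

Suppose $\delta\alpha=0$. By (\ref{residue}), for each $a$ the class $\lambda$ comes
from $B^{j+1}_Y(\log(D-D_a))$. So it is orthogonal to $\partial K^{j'}(D_a)$ under
(\ref{duality}). Since $C$ is compatible with the traces, this means that
$\langle\alpha,\xi\rangle_\phi=0$ for all $\xi$. Thus $\alpha=0$.

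Therefore $\delta$ is injective, and $H^i(\mathcal B^j)\to H^i(\mathcal B^j_0)$ is
zero. By Nakayama's lemma, $H^i(\mathcal B^j)=0$.
\end{step}
\end{proof}

A complete intersection of members of $|m_1A|,\dots,|m_cA|$ is said to be of
{\em type} $(m_1,\dots,m_c)$. Applying Proposition~\ref{smoothing}(1) to a divisor
with two components, we can add types.

\begin{cor}\label{additive}
Let $X$ be a smooth projective variety of dimension $d+c$, where $d,c\geq1$. Assume
that $mA$ is very ample for $m\geq m_0$, and consider only types with all entries
at least $m_0$. Assume that general complete intersections of dimension less than
$d$ are ordinary. If those of types $(a,m_2,\dots,m_c)$ and $(b,m_2,\dots,m_c)$ are
ordinary, then so is the one of type $(a+b,m_2,\dots,m_c)$.
\end{cor}

Let $P(d)$ be the following statement. {\em For every smooth projective variety $X$
with $\dim X>d$ which satisfies $(O_d)$ and for every ample $A$, a general complete
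intersection of dimension $d$ is ordinary if all entries of its type are large.}
Our induction also needs complete intersections through a given point.

\begin{prop}\label{point}
Assume $P(e)$ for all $e\leq d$. Let $X$ and $A$ be as in $P(d)$. If all entries of
the type are large, then, for every closed point $y$, a general complete
intersection of dimension $d$ through $y$ is ordinary.
\end{prop}

\begin{proof}
The case $d=0$ is Bertini's theorem. We use induction on $d$. Choose $m_0$ which
works for $P(e)$ with $e\leq d$ and for the present assertion in smaller
dimensions, and such that $mA$ is very ample for $m\geq m_0$.

\setcounter{step}{0}
\begin{step}
For a fixed $y$, we find one type with entries at least $3m_0$ for which the
assertion holds.

Let $\pi:\widetilde X\to X$ be the blow-up at $y$, with exceptional divisor $E$. We
have $\Omega^a_{\widetilde X,E}=\pi^*\Omega^a_X((a-1)E)$, and so
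$R\pi_*\Omega^a_{\widetilde X,E}=\Omega^a_X$ for $a\geq1$. By
Proposition~\ref{devissage}, $R\pi_*B^j_{\widetilde X,E}=B^j_X$. Since $E$ is
ordinary, $\widetilde X$ satisfies $(O_d)$.

Fix $b\geq 3m_0$ such that $b\pi^*A-E$ is ample, and let $m\gg0$. Consider the
complete intersection whose equations are of the form
$$\sum_{u=1}^m\epsilon^{m-u}s_u,\qquad
s_u\in H^0(X,\m_y^u\otimes\OO_X(mbA))\ \text{general}.$$
Its closure in the blow-up of $X\times\mathbb A^1$ at $(y,0)$ is regular near the
special fiber, and this fiber is simple normal crossing. Its strata are general
complete intersections in $\widetilde X$, in $\mathbb P^{\dim X}$ (through a
point) and in $E$. They are ordinary by $P(d)$ and $P(d-1)$. By
\cite[Proposition~1.10]{Illusie}, a proper semistable family over a discrete
valuation ring has an ordinary generic fiber if all strata of the special fiber
are ordinary. Our generic fiber passes through $y$.
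\end{step}

\begin{step}
We make the bound independent of $y$.

A type which works for $y$ also works in a neighborhood of $y$. So finitely many
types as in Step~1 cover $X$. It is therefore enough to show that we can raise the
first entry of a working type, all of whose entries are at least $3m_0$, by any $e$
with $m_0\leq e<2m_0$.

Let $Y$ be defined by the other equations and let $D_1$ be defined by the first one.
Let $D_2\in|eA|$ be general and let $G\sim D_1+D_2$ be general through $y$. In $Y$,
the stratum $D_1$ is ordinary by assumption and $D_1\cap G$ is ordinary by
induction. The strata contained in $D_2$ are general complete intersections. Indeed,
we may add to each of the other equations a multiple of the equation of $D_2$ which
does not vanish at $y$. Thus Proposition~\ref{smoothing}(1) applies.
\end{step}
\end{proof}

\section{Cohomology of the universal hypersurface section}

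In this section, we prove that a class in the middle degree survives on the
universal hypersurface section. First, we fix the data for the inductive step.

\begin{nasi}[Setting]\label{setting}
Let $p\geq3$ and $n\geq2$. Assume $P(e)$ for all $e\leq n-2$. Let $Y$ be a smooth
projective variety of dimension $n$ which satisfies $(O_{n-1})$, and let $A$ be
ample. Take $N\in\{n+2,n+3\}$ and $m\gg0$, and set
$$H:=mA,\qquad L:=NH,\qquad V:=H^0(Y,L),\qquad S:=|L|.$$
By Propositions~\ref{lefschetz}, \ref{bounded} and \ref{point} and by the Serre
vanishing theorem, the following hold. They remain true after extending $k$.
\begin{enumerate}
\item[(a)] A general complete intersection of codimension at least two of positive
multiples of $H$ is ordinary. In codimension at most $n$, the same is true for a
general one through any given point.
\item[(b)] Let $1\leq c\leq n$. Outside a closed subset of $S^c$ of codimension
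greater than $n+2$, the scheme $\Sing Z$ is finite and $H^i(Z^\circ,B^j)=0$ for
$i+j<n-c$.
\item[(c)] $H$ gives a projectively normal embedding whose image is cut out by
quadrics. For every closed point $x$, the space $H^0(\m_x^2\otimes L)$ is spanned by
the products of sections of $\m_x\otimes H$ and $\m_x\otimes(L-H)$.
\item[(d)] $L$ separates $np$-jets, its positive multiples have no higher
cohomology, and $\dim S\geq p(n+1)$.
\end{enumerate}
We identify a prime divisor $\Pi\subset S^c$ with its cone in $V^c$. We call $\Pi$
{\em invariant} if it is stable under $GL_c$. An invariant divisor dominates every
proper partial product of $S^c$. If $\Pi$ is not invariant, then $GL_c\cdot\Pi$ is
dense, so the complete intersection at the generic point of $\Pi$ is a generic one.
\end{nasi}

\begin{thm}[Connectivity theorem]\label{nori}
Let $Z$ be either $Y$ or the complete intersection at the geometric generic point of
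a prime divisor $\Pi\subset S^c$. Set $d:=\dim Z$ and let $1\leq j\leq d-1$. Let
$\mathcal Z\subset Z^\circ\times S$ be the universal divisor and let
$\mathcal Z^\circ$ be its smooth locus over $S$. Then
$$H^i(Z^\circ,B^j)\to H^i(\mathcal Z^\circ,B^j_{\mathcal Z^\circ/S})$$
is bijective for $i<d-j$ and injective for $i=d-j$.
\end{thm}

\begin{proof}
From now on set $i:=d-j$. Let $q$ denote the projections to $Z^\circ$ and let $s$ be
the universal section.

\setcounter{step}{0}
\begin{step}
We reduce the assertion to the vanishing of certain polynomials in $s$.

The locus $\mathcal S:=\mathcal Z\setminus\mathcal Z^\circ$ is smooth of codimension
$d$ in $\mathcal Z$, and it is the zero scheme of the differential $d_Zs$ along $Z$.
So the Koszul complex of $d_Zs$ gives an exact sequence
\begin{multline}\label{koszul}
0\to\Omega^a_{\mathcal Z/S}\to\Omega^{a+1}_Z(\mathcal Z)|_{\mathcal Z}\to\cdots\\
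\to\omega_Z((d-a)\mathcal Z)|_{\mathcal Z}
\to\omega_Z((d-a)\mathcal Z)|_{\mathcal S}\to0.
\end{multline}
It also gives a left resolution of $\Omega^a_{\mathcal Z/S}$ by the sheaves
$\Omega_Z^{a-u}(-u\mathcal Z)|_{\mathcal Z}$. Since $\OO_S(-u)$ is acyclic for
$0<u\leq p(n+1)$, we get $Rq_*\Omega^a_{\mathcal Z/S}=\Omega^a_{Z^\circ}$, and the
same for $\Omega'^a$.

For $\mathcal F=\Omega^a,\Omega^a_{\rm cl},B^a,\Omega'^a$, let $M(\mathcal F)$ be
the mapping fiber of
$\mathcal F_{Z^\circ}\to Rq_*\mathcal F_{\mathcal Z^\circ/S}$. Then
$M(\Omega^a)=Rq_*R\underline\Gamma_{\mathcal S}\Omega^a_{\mathcal Z/S}$. By
(\ref{koszul}), for $1\leq a\leq d$ this complex has no cohomology sheaf below
degree $d-a$, and
$$\mathcal H^{d-a}M(\Omega^a)=q_*\big(\omega_Z((d-a)\mathcal Z)|_{\mathcal S}\big).$$
The same vanishing holds for $\Omega'^a$. By Proposition~\ref{devissage}, $M(B^j)$
has no cohomology sheaf below degree $i$. Set $\mathcal G^j:=\mathcal H^iM(B^j)$. We
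have to show $H^0(Z^\circ,\mathcal G^j)=0$. Consider
$$\sigma:\mathcal G^j\to q_*\big(\omega_Z(i\mathcal Z)|_{\mathcal S}\big).$$
Its kernel embeds into $\mathcal G^{j+1}$. By descending induction on $j$, it is
enough to prove that $\sigma$ is injective for $j=d-1$, and that $\sigma$ kills the
global sections for every $j\leq d-1$.

Let $P$ be the image of a global section. For $x\in Z^\circ$, we regard $P(x,s)$ as a
form of degree $i$ on the space of those $s\in V$ whose restriction to $Z$ lies in
$\m_x^2$.
\end{step}

\begin{step}
We show that $\sigma$ is injective for $j=d-1$.

A local section of the kernel is represented by a $(d-1)$-form $\beta$ on $Z^\circ$
whose pull-back to $\mathcal Z^\circ$ is locally exact over $S$. Trivialize $L$ and
write $s=\sum a_\mu u_\mu$, where $(u_\mu)$ is a basis of $V$. Locally on
$\mathcal Z^\circ$, pulled back to $V\setminus\{0\}$, we have
$$\beta=d\rho+\sum da_\mu\wedge\rho_\mu,\qquad
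d\beta=d_Zs\wedge\omega=-\sum u_\mu\,da_\mu\wedge\omega$$
for some forms $\rho$, $\rho_\mu$ and $\omega$. Hence $u_\mu\omega=d\rho_\mu$ as
relative forms, and so $C(u_\mu\omega)=0$. By (d), the $u_\mu$ generate the
structure sheaf over that of the Frobenius twist. Thus $\omega=0$ as a relative
form, that is, $d\beta=0$. Now $C(\beta)$ is defined, and it vanishes on every
hyperplane of every tangent space. So $\beta$ is locally exact.
\end{step}

\begin{step}
We show that $P=0$ if $2i\leq d$.

Take general $f_1,\dots,f_i\in H^0(H)$ and $h_1,\dots,h_i\in H^0(L-H)$. Let
$\Lambda\subset Z$ be the zero scheme of the $h_a$, and let $T\subset\Lambda$ be the
zero scheme of the $f_a$. We claim that $T$ is ordinary. If $Z=Y$, this is (a).
Otherwise, the tuples in $V^c$ for which it fails form a proper closed subset, which
is stable under the translations by $(f_1H^0(L-H))^c$. If $\Pi$ were a component of
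this subset for general $f_a$ and $h_a$, then $\Pi$ would be stable under all these
translations. They span $V^c$, so the claim holds.

Let $s$ be the sum of $\sum f_ah_a$ and any linear combination of the equations of
$Z$. Along $\Lambda$ we have $d_Zs=\sum f_a\,dh_a$. So, near $T$, the inclusion
$\Lambda\times\{s\}\to\mathcal Z$ maps $\Lambda\setminus T$ into
$\mathcal Z^\circ$. Note that $\dim\Lambda=j$. Our section of $\mathcal G^j$
therefore gives a section of $\mathcal H^i_T(B^j_\Lambda)$, whose image in
$\mathcal H^i_T(\omega_\Lambda)$ is killed by $C$.

Let us compute this image. Let $\mathcal N$ be the normal bundle of $\Lambda$ in
$Z$. The natural maps
$\Omega^{j+b}_Z|_\Lambda\to\omega_\Lambda\otimes\bigwedge^b\mathcal N^\vee$ send
(\ref{koszul}), with $a=j$, to the Koszul complex of $f_1,\dots,f_i$ on $\Lambda$.
Hence the image is, up to sign, the section $P(\cdot,s)|_T$ of
$$\omega_Z(iL)|_T=\omega_T\subset\mathcal H^i_T(\omega_\Lambda).$$
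This inclusion is
$\mu\mapsto\mu\wedge d\log f_1\wedge\dots\wedge d\log f_i$, so it commutes with $C$.
Since $T$ is ordinary, $C$ is injective on $H^0(T,\omega_T)$. Thus $P(x,s)=0$ for
$x\in T$.

By specialization, $P(x,s)=0$ for all $s$ of the above form such that the $f_a$ and
the $h_a$ vanish at $x$. By (c), the domain of $P(x,\cdot)$ has a basis consisting of
such products $fh$ and of equations of $Z$. A monomial of degree $i$ involves at most
$i$ coordinates. Therefore $P=0$.
\end{step}

\begin{step}
We show that $P=0$ if $2i>d$. In this case $i\geq2$.

It is enough to prove $P(x,s)=0$ when $s|_Z$ has a non-degenerate Hessian at $x$.
Restrict the family to a general pencil through $s$. Since $p\neq2$, near $x$ it is
\'etale locally given by a non-degenerate quadratic form
$t:\mathbb A^d\to\mathbb A^1$, and (\ref{koszul}) restricts to the corresponding
sequence. Set $U:=\mathbb A^d\setminus\{0\}$ and use forms relative to $t$. We must
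show that $H^{i-1}(U,B^j)\to H^{i-1}(U,\Omega^j)$ is zero.

Give weight one to the coordinates and to their differentials. By (\ref{koszul}),
the target is one-dimensional of weight $2j-d<0$. By (\ref{cartier}), the source is
an iterated extension of subquotients of
$$H^{d-a-2}(U,\Omega^a)\quad\text{and}\quad H^{d-a-1}(U,\Omega'^a)
\qquad(0\leq a<j).$$
By (\ref{koszul}), the first groups vanish, and the weights of
$H^{d-a-1}(U,\Omega^a)$ are at most $2a-d$. Since $t$ has weight two, the weights of
the second groups are at most
$$p(2a-d)+2(p-1)\leq p(2j-d)-2<2j-d.$$
So the map is zero.
\end{step}
\end{proof}

\section{Poles of rational families of classes}

We keep Setting~\ref{setting}. In this section, we start from a cohomology class on
the generic member of $S$ and obtain a form of top degree by taking leading
coefficients at poles. The following result is needed to separate the polar divisors.

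\begin{prop}\label{hyperplane}
Let $1\leq c\leq n-1$ and let $(s_1,\dots,s_c)$ be the generic point of an invariant
prime divisor $\Pi$. Let $K$ be the algebraic closure of $k(s_1,\dots,s_{c-1})$.
Assume that the locus of $s_c$ over $K$ is a hyperplane $\{\lambda=0\}$, and let
$s_{c+1}$ be an independent generic point of this hyperplane. Then the zero scheme of
$s_1,\dots,s_{c+1}$ is ordinary.
\end{prop}

\begin{proof}
For a point $y$ of $Y$, set $V_y:=H^0(\m_y\otimes L)$.

\setcounter{step}{0}
\begin{step}
Assume that the hyperplane is not of the form $V_y$.

Consider the non-zero symmetric multilinear form $\lambda(f_1\cdots f_N)$ on
$H^0(H)^N$. Its irreducible factors define a partition of $\{1,\dots,N\}$ which is
stable under all permutations. So the form is either irreducible or equal to
$\prod\lambda_0(f_a)$ for a linear form $\lambda_0$. In the second case, (c) shows
that $\lambda_0$ is the evaluation at a point of $Y$, which we have excluded.

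Let $(f_1,\dots,f_N)$ be a generic zero of this irreducible form over $K(s_c)$. Any
$N-1\geq n+1$ of the $f_a$ are independent generic sections. Let $g$ be a further
generic point of the hyperplane. Consider the pencil $f_1\cdots f_N=\epsilon g$ on
the zero scheme of $s_1,\dots,s_c$. Since $\lambda$ does not vanish on
$f_aH^0(L-H)$, the sections $s_c$ and $g$ are generic modulo $f_a$. Thus all strata
contained in some $\{f_a=0\}$ are ordinary by (a). The generic member of the pencil
is ordinary by Proposition~\ref{smoothing}(1), or trivially if it has dimension zero.
The assertion follows by openness.
\end{step}

\begin{step}
Assume that the hyperplane is $V_y$.

Let $\Phi$ be the irreducible equation of $\Pi$, and consider its partial
differentials $d_1\Phi,\dots,d_c\Phi\in V^\vee$ at $(s_1,\dots,s_c)$. They are
non-zero by symmetry. The last one vanishes on $V_y$, so it lies in the cone over
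$Y$. By $GL_c$-invariance, all their linear combinations lie in this cone. Since $Y$
contains no line in the embedding by $L$, they all represent $y$.

Thus $y$ is a rational function on $\Pi$. For every $a$, if we replace $s_a$ by a
generic point of $V_y$, then we obtain another generic point of $\Pi$ with the same
$y$. Doing this for $a=1,\dots,c$ in turn, we see that $(s_1,\dots,s_c)$ is generic
in $V_y^c$ over $k(y)$. So our scheme is a generic complete intersection through
$y$, and (a) applies.
\end{step}
\end{proof}

Fix $j$ with $1\leq j\leq n-1$ and set $i:=n-1-j$. Let
$D_1,\dots,D_c\subset Y\times S^c$ be the universal divisors. Let $C_J$ be the
derived direct image on $S^c$ of $B^j_{D_J^\circ/S^c}$, and let $C_c$ be the total
complex of
$$\bigoplus_{|J|=1}C_J\to\bigoplus_{|J|=2}C_J\to\cdots,$$
where the first term is not shifted. These complexes have quasi-coherent cohomology
and commute with derived base change. Wherever the $D_J$ with $|J|\geq2$ are ordinary,
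we have $C_c\simeq\bigoplus_aC_{\{a\}}$.

We use the following standard remark. Let $C$ be such a complex on a regular scheme
and let $z$ be a point of codimension $h$. Then
$R\Gamma_z(C)=C\otimes^{\mathbb L}H^h_z(\OO)[-h]$, and $H^h_z(\OO)$ is a union of
modules of finite length. So, if the fiber of $C$ at $z$ has no cohomology below
degree $u$, then $R\Gamma_z(C)$ has none below degree $u+h$. Moreover, if no
$R\Gamma_z(C)$ has cohomology below degree $u$, then neither has $C$, and
$$H^0_z(\mathcal H^u(C))=H^u_z(C),\qquad
H^1_z(\mathcal H^u(C))\subset H^{u+1}_z(C).$$
By (b), $H^u_z(C_c)=0$ for $u<i+\min\{h,2\}$. Hence $\mathcal H^i(C_c)$ is the lowest
cohomology sheaf, it is torsion free, and its rational sections are regular as soon
as they are regular in codimension one.

By a {\em rational class} we mean an element of $K^j$ of the generic member of $S$
over $k(S)$. Rational classes $\beta_1,\dots,\beta_c$, placed on $D_1,\dots,D_c$,
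define a rational section $\nu_c$ of $\mathcal H^i(C_c)$.

\begin{thm}[Existence of poles]\label{poles}
Let $1\leq c\leq i+1$ and assume $\beta_1\neq0$. Then $\nu_c$ has a pole along an
invariant prime divisor $\Pi\subset S^c$. Let $t$ be a local equation of $\Pi$, let
$e>0$ be the order of the pole and let $Z$ be the complete intersection over
$k(\Pi)$. Then the value of $t^e\nu_c$ at the generic point of $\Pi$ is the image of
a non-zero class
$$\kappa\in H^{i+1-c}(Z^\circ,B^j).$$
\end{thm}

\begin{proof}
The second assertion follows from the first one. Indeed, the value is non-zero by
the choice of $e$. If $c\geq2$, then the $\beta_a$ are regular along $\Pi$ and the
$C_J$ with $2\leq|J|<c$ are acyclic there. So the value comes from the last term of
$C_c$. We prove the first assertion by induction on $c$.

\setcounter{step}{0}
\begin{step}
We treat the case $c=1$.

If $\beta_1$ had no pole, then it would be a global section of $\mathcal H^i(C_1)$.
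By Theorem~\ref{nori} for $Z=Y$, the space of these sections is $H^i(Y,B^j_Y)$,
which is zero by $(O_{n-1})$.
\end{step}

\begin{step}
Let $c\leq i$, and let $\Pi$, $t$, $e$, $Z$ and $\kappa$ be as in the statement. We
find a divisor in $S_{k(\Pi)}$ along which $\kappa$ does not restrict to zero.

Let $C$ be the derived direct image of $B^j_{\mathcal Z^\circ/S}$ on $S_{k(\Pi)}$,
and set $u:=i+1-c=\dim Z-j$. The generic fiber of $C$ is acyclic, because
$\Pi\times S$ is not invariant. By (b) and the above remark, $\mathcal H^u(C)$ is
the lowest cohomology sheaf and all its associated points have codimension one. By
Theorem~\ref{nori}, $\kappa$ gives a non-zero section of $\mathcal H^u(C)$. Hence
there is a prime divisor $\Theta$ at whose generic point this section is non-zero.

Let $z=(s_1,\dots,s_{c+1})$ be the corresponding point of $S^{c+1}$. It has
codimension two, and the zero scheme of $s_1,\dots,s_{c+1}$ is not ordinary.
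\end{step}

\begin{step}
We show that $z$ becomes generic if we omit any one of $s_1,\dots,s_c$.

By symmetry, we may omit $s_c$. Let $K$ be as in Proposition~\ref{hyperplane}.
Suppose that $s_{c+1}$ is not generic over $K$. Then its locus $\Theta_0$ over $K$
is a hypersurface, which becomes a geometric component of $\Theta$. The sections
which do not cut $Z$ in an ordinary scheme form a proper closed subset, stable under
translation by multiples of $s_c$. So its component $\Theta_0$ is stable too.

The vectors whose translations preserve the cone $\Theta_0$ form a linear subspace
of $\Theta_0$ defined over $K$. This subspace contains $s_c$, hence the locus of
$s_c$ over $K$, which is a hypersurface. Thus both loci are the same hyperplane. This
contradicts Proposition~\ref{hyperplane}.
\end{step}

\begin{step}
Suppose that $\nu_{c+1}$ has no pole along an invariant divisor. We derive a
contradiction.

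By Step~3, every prime divisor through $z$ other than $\Pi\times S$ dominates all
proper partial products. If it is not invariant, then all strata are generic along
it. So $\nu_{c+1}$ is regular along all these divisors. Again by Step~3, near $z$ we
have a distinguished triangle
$$C_{\{1,\dots,c+1\}}[-c]\to C_{c+1}\to C_c\oplus C_{\{c+1\}}.$$
Its first term is acyclic along $\Pi\times S$, so $t^e\nu_{c+1}$ is regular there.
Hence $t^e\nu_{c+1}$ is regular at $z$.

Restrict it to $t=0$. Its image in the third term is $(\kappa,0)$, because
$\beta_{c+1}$ is regular at $z$. So the connecting map kills $(\kappa,0)$. On this
class, the connecting map is the restriction to $\mathcal Z^\circ$ up to sign. This
contradicts the choice of $\Theta$.
\end{step}
\end{proof}

For $c=i+1$, we have $\dim Z=j$, so $\kappa$ is a form of top degree. Two such forms
can be evaluated at a common point.

\begin{prop}\label{meet}
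Let $c,c'\geq1$ with $c+c'=n$. Let $\Pi\subset S^c$ and $\Pi'\subset S^{c'}$ be
invariant prime divisors, and let $W$ and $W'$ be the complete intersections over
$k(\Pi)$ and $k(\Pi')$. Let $\kappa$ and $\kappa'$ be non-zero forms of top degree
on $W^\circ$ and $W'^\circ$. Then, over $k(\Pi\times\Pi')$, the intersection
$W\cap W'$ is smooth, and it contains a point at which neither form vanishes.
\end{prop}

\begin{proof}
Let $U\subset V$ be a general subspace of dimension $n$. Then $\Pi$ and $\Pi'$ cut out
non-empty divisors $\Pi_U\subset{\rm Gr}(c,U)$ and $\Pi'_U\subset{\rm Gr}(c',U)$. If
they contain a pair of complementary subspaces, then the smoothness follows.
Otherwise, for every $U_1\in\Pi_U$, the divisor $\Pi'_U$ is the Schubert divisor of
subspaces meeting $U_1$. This divisor determines $U_1$, so $\Pi_U$ is a point. Then
$c=c'=1$ and $\Pi=\Pi'$ is a hyperplane, and we apply Proposition~\ref{hyperplane}.

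Let $\mathcal W\subset Y\times\Pi$ be the closure of a component of $W$ on which
$\kappa\neq0$. It is a prime divisor in the universal complete intersection, which is
a bundle over $Y$ with irreducible fibers. The inverse image of a divisor on $Y$
surjects onto $S^c$, since $L$ is ample. Hence $\mathcal W$ dominates $Y$. Define
$\mathcal W'$ similarly. Then $\mathcal W\times_Y\mathcal W'$ has a component which
dominates both factors, and its dimension is $\dim(\Pi\times\Pi')$. By (b), the part
lying over the pairs with an infinite intersection has smaller dimension. So this
component dominates $\Pi\times\Pi'$, and its generic point is the required point.
\end{proof}

\section{Proof of the main theorems}

In this section, we first treat hypersurfaces and then complete the induction.

\begin{thm}\label{hypersurface}
In Setting~\ref{setting}, a general member of $|rL|$ is ordinary for $r\gg0$.
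\end{thm}

\begin{proof}
Let $r$ be large and suppose that a general member is not ordinary.

\setcounter{step}{0}
\begin{step}
We find classes on the components of a generic reducible divisor which are orthogonal
for every $\phi$.

Take generic $D_1,\dots,D_r\in S$ and a generic $\phi_0\in H^0(\OO_Y(\sum D_a))$. By
Corollary~\ref{middle} and Proposition~\ref{smoothing}(2), the pairing
$\langle\ ,\ \rangle_{\phi_0}$ is degenerate for some $j+j'=n$. Its matrix is square,
so we may assume $j\geq j'$. Let $\alpha=(\alpha_a)$ and $\xi=(\xi_a)$ be generic
vectors in the left and the right kernel. If $j=j'$, we take $\xi=\alpha$.

The pairing is linear in $\phi$, and its rank is maximal at $\phi_0$. Hence
$\langle\alpha,\xi\rangle_\phi=0$ for every $\phi$. Indeed, otherwise the rank at
$\phi_0+\epsilon\phi$ would be larger. By the remark after Definition~\ref{pairing},
the same orthogonality holds for every subset of the indices.

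Set $e_a:=(D_a,\alpha_a,\xi_a)$. It is a point of a variety whose dimension is
bounded by a number $M$ independent of $r$. The locus of $(e_1,\dots,e_r)$ over $k$
is stable under all permutations. In particular, all $\alpha_a$ and $\xi_a$ are
non-zero.
\end{step}

\begin{step}
We make $n+1$ of the $e_a$ independent and replace them by rational classes.

Let $\delta_u$ be the transcendence degree of $e_{u+1}$ over $k(e_1,\dots,e_u)$. By
symmetry, $M\geq\delta_0\geq\delta_1\geq\dots\geq0$. So $\delta_u=\delta_{u+n}$ for
some $u\leq nM$. Let $k'$ be the algebraic closure of $k(e_1,\dots,e_u)$. Any $n+1$
of the remaining $e_a$ are algebraically independent over $k'$. The $D_a$ are
independent over $k$, and $k'$ has transcendence degree at most $nM^2$. So at most
$nM^2$ of the $D_a$ fail to be generic over $k'$.

Since $r$ is large, we can choose $n+1$ of the remaining indices for which $D_a$ is
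generic over $k'$. Rename them $0,\dots,n$ and replace $k$ by $k'$. Then the fields
$k(e_0),\dots,k(e_n)$ are linearly disjoint over $k$.

Choose $k(D_a)$-linear maps $\ell_a:k(e_a)\to k(D_a)$ with $\ell_a(1)=1$ such that
the rational classes $\beta_a:=\ell_a(\alpha_a)$ and $\beta'_a:=\ell_a(\xi_a)$ are
non-zero. Let $s_a$ be an equation of $D_a$. For $g\in H^0(Y,(n+1)L)$, set
$\phi:=g/(s_0\cdots s_n)$. Applying $\ell_0\otimes\dots\otimes\ell_n$ to the
orthogonality relation, we obtain an identity
\begin{equation}\label{identity}
\sum_{a\neq b}\langle\beta_a,\beta'_b\rangle_\phi+\sum_a\Delta_a=0
\end{equation}
of rational functions on $S^{n+1}$. Here $\Delta_a$ is a finite sum of pairings
between two rational classes which are both placed on $D_a$.
\end{step}

\begin{step}
We bound the poles of the terms of (\ref{identity}).

Set $I:=\{1,\dots,j'\}$ and $I':=\{j'+1,\dots,n\}$. Write
$\beta_I:=\sum_{a\in I}\beta_a$, and so on. We apply Theorem~\ref{poles} to $\beta_I$
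with $c=j'$, and to $\beta'_{I'}$ with $c=j$. We obtain $\Pi$, $t$, $e$ and a form
$\kappa$ of top degree on $W^\circ$, where $W=D_I$. Likewise we obtain $\Pi'$, $t'$,
$e'$ and $\kappa'$ on $W'^\circ$, where $W'=D_{I'}$.

Let $R$ be the local ring of $S^{n+1}$ at the generic point of
$S\times\Pi\times\Pi'$. It is regular with parameters $t$ and $t'$. We choose the
equations $s_a$ over $R$. Every stratum $D_J$ with $J\neq I,I'$ is smooth over $R$,
and it is ordinary if $|J|\geq2$. This follows from Proposition~\ref{meet} if
$J\supset I\cup I'$, and from the last paragraph of Setting~\ref{setting} otherwise.

Set $D:=\sum_{a=0}^nD_a$, $D^I:=\sum_{a\in I}D_a$ and
$D^{I'}:=\sum_{a\in I'}D_a$. Then $\Sing D_I$ is disjoint from $D-D^I$, and similarly
for $I'$. Let $Y^\circ\subset Y_R$ be the complement of
$\Sing D_I\cup\Sing D_{I'}$. On $Y^\circ$, the divisor $D$ is relatively simple
normal crossing.

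The class $t^e\beta_I$ is defined over $R$ in the complex $C_{j'}$. For
$J\subset I$, adding zeros along $D-D^I$ does not change the cohomology of
$D_J^\circ$, since the new strata are ordinary. So (\ref{restriction}), with $E=D^I$
and $G=D-D^I$, extends $\partial(t^e\beta_I)$ to a class with supports
$$\gamma\in H^{j'}_{D^I}(Y^\circ,\Omega^j_{Y,D}).$$
In the same way, $\partial(t'^{e'}\beta'_{I'})$ extends to a class $\gamma'$ with
supports in $D^{I'}$. The product $\gamma\wedge\gamma'$ has supports in
$D^I\cap D^{I'}$, which lies in $Y^\circ$ and is proper over $R$. Therefore
$$v:=t^et'^{e'}\langle\beta_I,\beta'_{I'}\rangle_\phi
=\Tr(\phi\,\gamma\wedge\gamma')\in R.$$

Over $R[1/t]$, the same construction applies to any rational class on a single $D_a$
with $a\notin I'$. The resulting class has supports in $D_a$, which lies in $Y^\circ$
there. So the terms of (\ref{identity}) with no index in $I'$ belong to $R[1/t]$.
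Similarly, those with no index in $I$ belong to $R[1/t']$. Thus
$$\langle\beta_I,\beta'_{I'}\rangle_\phi+\langle\beta_{I'},\beta'_I\rangle_\phi
\in R[1/t]+R[1/t'].$$

If $j>j'$, then $|I'|\geq2$, and $B^j$ vanishes on $D_{I'}^\circ$, which has relative
dimension $j'$. So $\beta_{I'}$ has no pole along $\Pi'$, and the second term belongs
to $R[1/t]$. If $j=j'$, then $\beta'_a=\beta_a$, and the two terms are equal. Since
$p\neq2$, in both cases we get
$$\frac{v}{t^et'^{e'}}\in R[1/t]+R[1/t'].$$
Because $e,e'>0$, this implies that $v$ lies in the maximal ideal of $R$.
\end{step}

\begin{step}
We choose $g$ such that $v$ is a unit.

We compute on the geometric closed fiber. By Theorem~\ref{poles}, $\gamma$ and
$\gamma'$ come from $\kappa$ and $\kappa'$. So they have supports in $W$ and $W'$, and
the value of $v$ is a sum of local contributions at the points $z\in W\cap W'$.

Trivialize $L$ near $z$. The equations $x_1,\dots,x_{j'}$ of $W$ and
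$y_1,\dots,y_j$ of $W'$ are coordinates, and $s_0(z)\neq0$. Write
$$\kappa=w\,dy_1\wedge\dots\wedge dy_j,\qquad
\kappa'=w'\,dx_1\wedge\dots\wedge dx_{j'},$$
and set $x:=\prod x_a$ and $y:=\prod y_b$. For the resolution
$$0\to x\OO\to\OO\to\bigoplus\OO/(x_a)\to\dots\to\OO/(x_1,\dots,x_{j'})\to0,$$
the connecting map sends $1$, up to sign, to the generalized fraction with numerator
$x$ and denominators $x_1,\dots,x_{j'}$. Hence, up to sign,
$$\gamma=\begin{bmatrix}xw\,dy_1\wedge\dots\wedge dy_j\\
x_1,\dots,x_{j'}\end{bmatrix},\qquad
\gamma'=\begin{bmatrix}yw'\,dx_1\wedge\dots\wedge dx_{j'}\\
y_1,\dots,y_j\end{bmatrix}.$$
Since $\phi=g/(s_0xy)$, the value of $v$ is
$$\sum_{z\in W\cap W'}\pm\frac{g(z)\,w(z)\,w'(z)}{s_0(z)}.$$

By (d) and the Koszul complex, the sections of $(n+1)L$ take arbitrary values on
$W\cap W'$. By Proposition~\ref{meet}, $w(z)w'(z)\neq0$ for some $z$. So the sum is
non-zero for some $g\in H^0(Y,(n+1)L)$. This contradicts Step~3.
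\end{step}
\end{proof}

We can now finish the induction on the dimension.

\begin{proof}[Proof of Theorem~\ref{0main} and Theorem~\ref{0ci}]
We prove $P(d)$ by induction on $d$. The statement $P(0)$ is Bertini's theorem. Let
$d\geq1$, and let $X$ satisfy $(O_d)$. Choose $m_0$ as in Corollary~\ref{additive} and
as in Proposition~\ref{lefschetz} with $\ell=0$.

First, assume $\dim X=d+1=:n$. The integers $b\geq m_0$ such that a general member of
$|bA|$ is ordinary form a semigroup by Corollary~\ref{additive}. By
Theorem~\ref{hypersurface}, for every large $m$ it contains all large multiples of
$(n+2)m$ and of $(n+3)m$. Hence it contains all large integers.

Second, assume $\dim X=d+c$ with $c\geq2$. For each of the finitely many types
$(m_1,\dots,m_{c-1})$ with $m_0\leq m_a<2m_0$, choose a smooth complete intersection
of this type. It has dimension $d+1$ and satisfies $(O_d)$ by
Proposition~\ref{lefschetz}. By the first case, a general complete intersection of
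type $(m_1,\dots,m_{c-1},b)$ is ordinary for all large $b$. By
Corollary~\ref{additive}, the same bound on $b$ works for all
$m_1,\dots,m_{c-1}\geq m_0$. This proves $P(d)$.

In Theorem~\ref{0ci}, (1) now implies (3) by Proposition~\ref{point}. By openness,
(3) implies (2). By Proposition~\ref{lefschetz}, (2) implies (1).
Theorem~\ref{0main} follows from the case $c=1$.
\end{proof}

\begin{rem}
The assumption $p\neq2$ is used in Step~4 of Theorem~\ref{nori}, and for $j=j'$ in
Step~3 of Theorem~\ref{hypersurface}. We do not know whether the main theorems hold
in characteristic two.
\end{rem}

\section{Examples}

In this section, we illustrate the hypotheses of Theorem~\ref{0ci}. First, the
ambient variety need not be ordinary, and the bound on the degrees cannot be dropped.

\begin{ex}
Let $X$ be any smooth complete intersection of dimension $n\geq2$ in a projective
space. By Bott's formula, Proposition~\ref{lefschetz} holds for the projective space
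with $\ell=0$ and $m_0=1$. Hence $X$ satisfies $(O_{n-1})$, and its general
hypersurface sections of large degree are ordinary.

This applies to the Fermat surface of degree $p+1$. On the other hand, every smooth
plane section of this surface has an equation $\sum a_{uv}x_ux_v^p=0$. So it is
isomorphic to the Hermitian curve, which is supersingular.
\end{ex}

Second, condition (1) can fail in every positive dimension.

\begin{ex}
Let $X$ be an abelian variety which is not ordinary. Then $H^0(X,B^1_X)\neq0$. By
Proposition~\ref{lefschetz}, no complete intersection in $X$ of positive dimension
and large degrees is ordinary.
\end{ex}

\end{document}
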